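\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ol}{\overline}

\title[Undecidable $R$-equivalence]{Smooth projective varieties with undecidable $R$-equivalence}
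\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Manin's $R$-equivalence on a fixed smooth projective variety can be algorithmically undecidable. Examples exist among threefolds over $\Q$, among varieties over $\ol\Q$, and among geometrically rational fourfolds and quartic hypersurfaces over $\Q(t)$. In each of these classes, every recursively enumerable equivalence relation on $\N$ is induced by $R$-equivalence on a computable sequence of rational points. On the fourfolds, all points of the sequence have the same class in the Chow group.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a projective variety over a field $k$. Two points of $X(k)$ are \emph{directly linked} if they lie in $\varphi(\P^1(k))$ for some $k$-morphism $\varphi:\P^1\to X$. The equivalence relation generated by direct links is called \emph{$R$-equivalence}. It was introduced by Manin \cite{Ma74} in his study of cubic hypersurfaces.

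Much of the work on this relation concerns the size of the quotient $X(k)/R$. The quotient is finite for smooth compactifications of tori over fields finitely generated over $\Q$, by Colliot-Th\'el\`ene and Sansuc \cite{CS77}, and for smooth rationally connected varieties over local fields of characteristic zero, by Koll\'ar \cite{Ko99}. Finiteness for rationally connected varieties over number fields is open; see \cite{CT11, Wi22}. Over $\Q(t)$, Koll\'ar found smooth quartic hypersurfaces with infinitely many classes \cite[Section 5]{Ko04}.

Suppose that $k$ is a computable field, such as $\Q$, $\ol\Q$ or $\Q(t)$. By listing all chains of rational curves, we see that $R$-equivalence on $X(k)$ is recursively enumerable. It is therefore decidable whenever $X(k)/R$ is finite. In general one is left with the following problem.

\begin{question}\label{que}
Let $X$ be a smooth projective variety over a computable field $k$. Is there an algorithm which decides whether two points of $X(k)$ are $R$-equivalent? Is there one when $X$ is rationally connected?
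\end{question}

We are not aware of an earlier answer to either part; see \cite{Po14} for a survey of related decision problems. We show that both answers are negative. In fact, recursive enumerability is the only constraint. Throughout the paper, we fix an arbitrary \emph{recursively enumerable equivalence relation} $\approx$ on $\N$.

\subsection{Smooth projective varieties}

Our examples of low dimension exist over the following fields.

\begin{assumption}\label{ass}
The field $k$ has characteristic zero, and we are given an elliptic curve $E$ over $k$, a point $P\in E(k)$ and a homomorphism $\pi:E(k)\to\Z$ with $\pi(P)=1$.
\end{assumption}

Such data exist if $k$ is finitely generated over $\Q$, and if $k=k_0(s)$ for any field $k_0$ of characteristic zero. Indeed, take $y^2=x^3+x+1$ in the first case and $y^2=x^3+sx+1$ in the second. The point $(0,1)$ has infinite order, and $E(k)$ is finitely generated by the theorems of Mordell--Weil and Lang--N\'eron.

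\begin{theorem}\label{thmA}
\hfill
\begin{enumerate}
\item Under Assumption \ref{ass}, there are a smooth projective threefold $X$ over $k$ and a morphism $\iota:E\to X$ such that $\iota(3^mP)$ and $\iota(3^nP)$ are $R$-equivalent if and only if $m\approx n$.
\item There are a smooth projective variety $X$ over $\Q$ and a computable sequence $x_n\in X(\Q)$ such that, over any field of characteristic zero, $x_m$ and $x_n$ are $R$-equivalent if and only if $m\approx n$.
\end{enumerate}
\end{theorem}

\subsection{Rationally connected varieties}

The varieties in Theorem \ref{thmA} carry few rational curves. Our main result shows that the same behaviour occurs on varieties which become rational over a quadratic extension.

\begin{theorem}\label{thmB}
\hfill
\begin{enumerate}
\item Under Assumption \ref{ass}, let $a\in k$ be a non-square and put $K=k(t)$. There are a smooth projective fourfold $X$ over $K$, rational over $K(\sqrt a)$, and a morphism $\iota:E_K\to X$ with the following properties. The points $x_n:=\iota(3^nP)$ all have the same class in $\CH_0(X)$. Over any field between $k(t)$ and $k((t))$, the points $x_m$ and $x_n$ are $R$-equivalent if and only if $m\approx n$.
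\item There are a smooth Fano quartic hypersurface $X$ over $\Q(t)$ and a computable sequence $x_n\in X(\Q(t))$ such that, over any field between $\Q(t)$ and $\R((t))$, the points $x_m$ and $x_n$ are $R$-equivalent if and only if $m\approx n$.
\end{enumerate}
\end{theorem}

Part (1) applies, for instance, to $K=\Q(t)$ and $K=\C(s,t)$.

Let $S\subset\N$ be recursively enumerable and not recursive, and let $\approx$ be the relation whose only class with more than one element is $S$. We obtain the answer to Question \ref{que}.

\begin{corollary}\label{cor}
In each of the following cases, there are a variety $X$ and a rational point $x$ on it such that no algorithm decides whether a given rational point of $X$ is $R$-equivalent to $x$:
\begin{enumerate}
\item $X$ is a smooth projective threefold over $\Q$;
\item $X$ is a smooth projective variety over $\ol\Q$;
\item $X$ is a smooth projective geometrically rational fourfold over $\Q(t)$;
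\item $X$ is a smooth Fano quartic hypersurface over $\Q(t)$.
\end{enumerate}
\end{corollary}

\begin{remark}
For smooth proper $X$, Asok and Morel identify $X(k)/R$ with $\pi_0^{\A^1}(X)(k)$ \cite[Theorem 2.4.3]{AM11}. Thus it is also undecidable whether two rational points lie in the same $\A^1$-connected component.

Taking $\approx$ to be equality in Theorem \ref{thmB} (1), we get infinitely many $R$-equivalence classes inside one rational equivalence class. The recent preprints \cite{Pr26a, Pr26b} also concern the gap between $R$-equivalence and its abelian invariants.
\end{remark}

\begin{remark}
Our results leave Question \ref{que} open for smooth surfaces, and for rationally connected varieties over number fields. In the latter case, an undecidable example would disprove the finiteness of $X(k)/R$.
\end{remark}

In Section \ref{sec2} we realize $\approx$ on a singular variety $Z$ which is a union of lines. The encodings used there are classical. One is Minsky's arithmetization of register machines \cite{Mi61}, which also underlies Conway's generalized Collatz problems \cite{Co72}. The other is Mihailova's fibre product \cite{Mi58}. The use of an elliptic curve as a model of $\Z$ goes back to Denef \cite{De78}. In Section \ref{sec3} we move $Z$, when it is a surface, into a rational threefold.

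It remains to place $Z$ in a smooth variety without creating new equivalences. This is done by a branched cover in Section \ref{sec4} and by a degeneration in Section \ref{sec5}. The idea of degenerating to a variety whose rational points all lie on a prescribed subvariety is Koll\'ar's \cite{Ko04}, and our quartics have the same shape as his.

\medskip\noindent
{\bf Notation and convention.}
All fields have characteristic zero. Varieties are reduced. Those in the statements above are geometrically integral, while auxiliary ones may be reducible. A \emph{resolution} is a projective resolution of singularities which is an isomorphism over the smooth locus, and we identify this locus with its preimage.

\section{Unions of lines attached to correspondences}\label{sec2}

In this section, we attach a union of lines to a correspondence between abelian varieties. We then give two correspondences which encode $\approx$.

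\subsection{Graphs and their realizations}

\begin{definition}
A \emph{graph} over $k$ is a pair of morphisms $f,g:T\to W$, where $T$ and $W$ are non-empty finite disjoint unions of abelian varieties over $k$ and $W=f(T)\cup g(T)$. We put $V:=T\sqcup W$. For an extension $k'/k$, we denote by $\sim$ the equivalence relation on $V(k')$ generated by
$$f(x)\sim x\sim g(x),\qquad x\in T(k').$$
\end{definition}

Choose closed embeddings $T\subset\P(U_T)$ and $W\subset\P(U_W)$, and regard the two projective spaces as disjoint linear subspaces of
$$\P^N:=\P(U_T\oplus U_W).$$
The \emph{realization} of the graph is the union $Z\subset\P^N$ of the lines joining $x$ to $f(x)$ and of the lines joining $x$ to $g(x)$, for $x\in T$. It is the union of the images of two $\P^1$-bundles over $T$. In particular it is closed, and it contains $V$.

\begin{lemma}\label{lem-real}
For every extension $k'/k$, two points $v,v'\in V(k')$ are $R$-equivalent in $Z_{k'}$ if and only if $v\sim v'$.
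\end{lemma}

\begin{proof}
If $v\sim v'$, then the two points are joined by a chain of lines defined over $k'$.

For the converse, note that the two linear projections of $\P^N$ restrict to morphisms
$$p_T:Z\setminus W\to T,\qquad p_W:Z\setminus T\to W.$$
A point $z\in Z\setminus V$ lies on the line joining $p_T(z)$ to $p_W(z)$, and $p_W(z)$ is equal to $f(p_T(z))$ or to $g(p_T(z))$. Let $\rho:Z(k')\to V(k')$ be the identity on $W(k')$ and $p_T$ elsewhere. Then $\rho$ is the identity on $V(k')$.

Let $\varphi:\P^1_{k'}\to Z_{k'}$ be non-constant. As $V$ contains no rational curve, $\varphi$ does not factor through $V$, and the rational maps $p_T\circ\varphi$ and $p_W\circ\varphi$ are constant. Their values are a point $x\in T(k')$ and a point $y\in\{f(x),g(x)\}$. The image of $\varphi$ is the line joining $x$ to $y$, and $\rho$ sends the $k'$-points of this line to $\{x,y\}$. Hence $\rho$ sends $R$-equivalent points to $\sim$-equivalent points.
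\end{proof}

\subsection{A graph of elliptic curves}

The next proposition produces infinitely many disjoint copies of $\approx$. This will allow us to discard finitely many classes in Section \ref{sec3}.

\begin{proposition}\label{pro-machine}
Under Assumption \ref{ass}, there is a graph over $k$, all of whose components are copies of $E$, and a component $E_h$ of $W$, with the following property. The points
$$z_{\nu,n}:=2^\nu3^nP\in E_h(k)\qquad(\nu\ge1,\ n\ge0)$$
satisfy $z_{\nu,m}\sim z_{\nu',n}$ in $V(k)$ if and only if $\nu=\nu'$ and $m\approx n$.
\end{proposition}

\begin{proof}
Choose total recursive functions $A,B:\N\to\N$ such that
$$\{(m,n)\mid m\approx n\}=\{(A(e),B(e))\mid e\in\N\}.$$
Recall that a register machine has finitely many registers with values in $\N$ and a finite set $I$ of states, one of which is the halting state $h$. Every other state $i$ carries one instruction, of one of two kinds:
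\begin{itemize}
\item[(a)] add $1$ to a given register and go to the state $i'$;
\item[(b)] if a given register is positive, subtract $1$ from it and go to $i'$; otherwise go to $i''$.
\end{itemize}
Such machines compute all recursive functions \cite{Mi61}, and a register can be emptied by a loop of type (b). Combining machines for $A$ and $B$, we obtain a machine with $d$ registers and two states $i_A$, $i_B$ which behaves as follows. Started in the state $i_A$ with any contents $(e,r_2,\dots,r_d)$, it halts with contents $(A(e),0,\dots,0)$. The same holds for $i_B$ and $B$.

Let $\ell_1=3,\ell_2,\dots,\ell_d$ be distinct odd primes. We represent the contents $(r_1,\dots,r_d)$ by any integer $c\prod\ell_j^{r_j}$ with $c$ prime to $\ell_1\cdots\ell_d$. A step of the machine then becomes a map
$$\mathrm{next}:(I\setminus\{h\})\times\Z\to I\times\Z.$$
Explicitly, let $\ell$ be the prime of the register used in the state $i$. The pairs $(\xi,\mathrm{next}(\xi))$ with $\xi\in\{i\}\times\Z$ form the following families, parametrized by $z\in\Z$:
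\begin{align*}
&\big((i,z),(i',\ell z)\big) &&\text{in case (a)},\\
&\big((i,\ell z),(i',z)\big)\ \text{ and }\ \big((i,\ell z+b),(i'',\ell z+b)\big),\ 0<b<\ell, &&\text{in case (b)}.
\end{align*}
We add one more family,
\begin{equation}\label{eq-link}
\big((i_A,z),(i_B,z)\big).
\end{equation}
Let $\equiv$ be the equivalence relation on $I\times\Z$ generated by all these pairs. We claim that, for $c,c'$ prime to $\ell_1\cdots\ell_d$,
\begin{equation}\label{eq-claim}
(h,3^mc)\equiv(h,3^nc')\iff c=c'\text{ and }m\approx n.
\end{equation}
If $(m,n)=(A(e),B(e))$, then
$$(h,3^mc)\equiv(i_A,3^ec)\equiv(i_B,3^ec)\equiv(h,3^nc).$$
For the other implication, define a function $\theta$ on $I\times\Z$. If the orbit of $\xi$ under $\mathrm{next}$ ends at $(h,3^nc)$ with $c$ prime to $\ell_1\cdots\ell_d$, let $\theta(\xi)$ be the pair formed by $c$ and the $\approx$-class of $n$. In all other cases put $\theta(\xi)=*$. Clearly $\theta(\xi)=\theta(\mathrm{next}(\xi))$.

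The function $\theta$ also agrees on the two members of \eqref{eq-link}. Indeed, both values are $*$ if $z=0$. If $z=c\,3^e\prod_{j\ge2}\ell_j^{r_j}$, the two orbits end at $(h,3^{A(e)}c)$ and $(h,3^{B(e)}c)$, and $A(e)\approx B(e)$. So $\theta$ is constant on $\equiv$-classes, which proves \eqref{eq-claim}.

Now let $W$ be the disjoint union of copies $E_i$ of $E$, for $i\in I$. Each of our finitely many families has the form $\big((i,\alpha z+b),(i',\alpha'z+b')\big)$ with $\alpha,\alpha'\ge1$. To this family we attach a component $E$ of $T$, on which we set
$$f(x)=\alpha x+bP\in E_i,\qquad g(x)=\alpha'x+b'P\in E_{i'}.$$
Every state occurs in some family, so $W=f(T)\cup g(T)$.

The map $I\times\Z\to W(k)$, $(i,z)\mapsto zP\in E_i$, sends $\equiv$-equivalent elements to $\sim$-equivalent points. The homomorphism $\pi$ defines a left inverse $W(k)\to I\times\Z$. For $x\in T(k)$, this left inverse sends $(f(x),g(x))$ to the pair with parameter $\pi(x)$ in the corresponding family. Hence $\sim$ induces $\equiv$ on $I\times\Z$. We conclude by applying \eqref{eq-claim} with $c=2^\nu$ and $c'=2^{\nu'}$.
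\end{proof}

\subsection{A graph of abelian eightfolds}

The previous construction tests divisibility in $E(k)$, so it does not survive passage to $\ol k$. The next one is insensitive to the ground field.

\begin{proposition}\label{pro-group}
There are a graph over $\Q$, with $W$ connected, and a computable sequence $z_n\in W(\Q)$ such that, for every extension $k'/\Q$, we have $z_m\sim z_n$ in $V(k')$ if and only if $m\approx n$.
\end{proposition}

\begin{proof}
The group with generators $\gamma_n$ ($n\in\N$) and relations $\gamma_m=\gamma_n$ ($m\approx n$) is free on the set of $\approx$-classes. By \cite{HNN49}, it embeds into a recursively presented group on two generators, the $\gamma_n$ being sent to explicit words. By \cite{Hi61}, the latter group embeds into a finitely presented group $G$.

Write $G$ as a quotient of a free group $\Gamma$ of finite rank by finitely many relators. We have obtained a computable sequence $w_n\in\Gamma$ such that $w_m$ and $w_n$ agree in $G$ exactly when $m\approx n$. As in \cite{Mi58}, the subgroup
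$$M:=\{(w,w')\in\Gamma\times\Gamma\mid w=w'\text{ in }G\}$$
is generated by the pairs $(\gamma,\gamma)$, with $\gamma$ in a basis of $\Gamma$, and the pairs $(r,1)$, with $r$ a relator. Call these generators $\mu_1,\dots,\mu_s$.

Embed $\Gamma$ into $\mathrm{SL}_2(\Z)$. Then $\Gamma\times\Gamma$ acts by left multiplication on $\Lambda:=\mathrm{Mat}_2(\Z)\times\mathrm{Mat}_2(\Z)$. Choose an elliptic curve $E$ over $\Q$ and a point $P\in E(\Q)$ of infinite order, and put
$$W:=\Lambda\otimes E\simeq E^8,\qquad z_n:=(w_n,1)\otimes P.$$
Let $T$ consist of $s$ copies of $W$, with $f=\mathrm{id}$ and $g=\mu_i$ on the $i$-th copy.

Two points of $W(k')$ are $\sim$-equivalent exactly when they lie in the same $M$-orbit. Since $\lambda\mapsto\lambda\otimes P$ is injective and equivariant, $z_m\sim z_n$ holds if and only if $(w_nw_m^{-1},1)\in M$, that is, if and only if $m\approx n$.
\end{proof}

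\section{A model in a rational threefold}\label{sec3}

In this section we work under Assumption \ref{ass}, and $Z\subset\P^N$ is the realization of the graph of Proposition \ref{pro-machine}. Thus $Z$ has pure dimension two and $V$ is a curve. A projection of $Z$ to $\P^3$ creates double curves, along which unrelated lines may meet. We remove these by a blow-up.

\begin{proposition}\label{pro-model}
There are a birational morphism $\beta:Y\to\P^3$ from a geometrically integral projective $k$-variety, a closed subvariety $Z'\subsetneq Y$, a finite closed subset $F\subset Z$ and an injective morphism $j:Z\setminus F\to Z'$ such that:
\begin{enumerate}
\item $Y$ is smooth along $j(V\setminus F)$;
\item if $\mathcal C\subset Z(k)$ is an $R$-equivalence class disjoint from $F$, then $j(\mathcal C)$ is a union of $R$-equivalence classes of $Z'(k)$.
\end{enumerate}
\end{proposition}

\begin{proof}
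Let $\lambda:Z\to\P^3$ be the projection from a general linear subspace of codimension four, defined over $k$. The centre misses $Z$, so $\lambda$ is finite.

The triples $(z,z',y)$, where $z\ne z'$ lie in $Z$ and $y$ lies on the line through them, form a variety of dimension five. Those with $z\in V$ form a variety of dimension four. The condition that $y$ lie in the general centre has codimension four. Hence the pairs $z\neq z'$ with $\lambda(z)=\lambda(z')$ form a set of dimension at most one, and only finitely many of them have $z\in V$. In particular, $\lambda$ is birational onto $\ol Z:=\lambda(Z)$.

The inverse $\ol Z\dashrightarrow Z\subset\P^N$ is given by forms $G_0,\dots,G_N$ on $\P^3$ of equal degree, which do not all vanish on any component of $\ol Z$. Let $\mathfrak a\subset\mathcal O_{\P^3}$ be the ideal sheaf generated by these forms and the ideal of $\ol Z$. Its zero scheme has dimension at most one. The blow-up of $\ol Z$ along $\mathfrak a\mathcal O_{\ol Z}$ is the closure of the graph of the inverse map, so it is isomorphic to $Z$.

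Put $U:=\P^3\setminus\lambda(V)$. Let $\Delta\subset\P^3$ be the scheme-theoretic closure of the zero scheme of $\mathfrak a|_U$. Then $\dim\Delta\le1$ and $\Delta\cap\lambda(V)$ is finite. We let $\beta:Y\to\P^3$ be the blow-up of $\Delta$, and $Z'$ the strict transform of $\ol Z$. By construction, $Z'$ is isomorphic to $Z$ over $U$ and to $\ol Z$ over $\P^3\setminus\Delta$.

Let $\Sigma$ be the finite set of points of $\lambda(V)$ which lie on $\Delta$ or have more than one geometric preimage in $Z$, and put $F:=\lambda^{-1}(\Sigma)$. The isomorphism over $U$ and the map $\lambda$ over $\P^3\setminus\Delta$ glue to a morphism
$$j:Z\setminus F\to Z'\setminus\beta^{-1}(\Sigma),\qquad\beta\circ j=\lambda.$$
It is bijective on geometric points. As the characteristic is zero, it is bijective on $k'$-points for every extension $k'/k$. Assertion (1) holds because $\lambda(V\setminus F)$ does not meet $\Delta$.

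For (2), let $\varphi:\P^1\to Z'$ be a $k$-morphism with $\varphi(c_0)=j(z)$, where $c_0\in\P^1(k)$ and $z\in\mathcal C$. The generic point of $\P^1$ maps into $Z'\setminus\beta^{-1}(\Sigma)$, so it lifts through $j$. The lift extends to a morphism $\psi:\P^1\to Z$ with $\lambda\circ\psi=\beta\circ\varphi$, and $j\circ\psi=\varphi$ on $\psi^{-1}(Z\setminus F)$.

Since $\lambda(\psi(c_0))=\lambda(z)\notin\Sigma$, we have $\psi(c_0)\notin F$, and hence $\psi(c_0)=z$. It follows that $\psi(c)\in\mathcal C$ for every $c\in\P^1(k)$. Then $\psi(c)\notin F$, and $\varphi(c)=j(\psi(c))\in j(\mathcal C)$.
\end{proof}

Proposition \ref{pro-model} remains true if $F$ is enlarged. Embed $Y$ into some $\P^r$, with coordinates $\xi_0,\dots,\xi_r$ none of which vanishes on a component of $j(V\setminus F)$. After enlarging $F$, no $\xi_l$ has a zero on $j(V\setminus F)$.

The set $F$ meets only finitely many $R$-equivalence classes of $Z(k)$. By Lemma \ref{lem-real} and Proposition \ref{pro-machine}, we can therefore fix $\nu\ge1$ such that the classes of all the points
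$$z_n:=z_{\nu,n}=2^\nu3^nP\in E_h(k)$$
are disjoint from $F$. We record what will be used later.

\begin{corollary}\label{cor-model}
With these choices, the following hold.
\begin{enumerate}
\item If $v\in V(k)$ and $v\sim z_n$ for some $n$, then $j$ is defined at $v$, and $j(v)$ is a smooth point of $Y$ at which no $\xi_l$ vanishes.
\item If $j(z_m)$ and $j(z_n)$ are $R$-equivalent in $Z'$, then $m\approx n$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from the choice of $F$ and $\nu$. In (2), Proposition \ref{pro-model} (2) and the injectivity of $j$ show that $z_m$ and $z_n$ are $R$-equivalent in $Z$. Now apply Lemma \ref{lem-real} and Proposition \ref{pro-machine}.
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{sec4}

We begin with two lemmas. The first one lifts the chains of lines of $Z$ to a smooth variety. The second one rules out other chains.

\begin{lemma}\label{lem-lift}
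Let $Z$ be the realization of a graph over $k$, and let $Z^\circ\subset Z$ be an open subset containing a $\sim$-class $\mathcal C\subset V(k)$. Let $K/k$ be an extension, let $X\to X'$ be a resolution of a projective $K$-variety, and let $\sigma:Z^\circ_K\to X'$ be a morphism which sends $\mathcal C$ into the smooth locus. Then any two points of $\sigma(\mathcal C)$ are $R$-equivalent in $X$.
\end{lemma}

\begin{proof}
It suffices to link $\sigma(x)$ to $\sigma(y)$ when $x\in T(k)\cap\mathcal C$ and $y\in\{f(x),g(x)\}$. On the line $L$ through $x$ and $y$, the map $\sigma$ is defined, with values in the smooth locus, on an open set containing both points. This gives a rational map $L_K\dashrightarrow X$, which extends to the required morphism.
\end{proof}

Let $Y\subset\P^r$ be a projective $k$-variety and $Z'\subset Y$ a closed subset. Suppose that $Z'$ is the zero set in $\P^r$ of forms $f_1,\dots,f_s$ of degree $d$. Let $H_0,\dots,H_r$ be forms of degree $d$ without common zero in $\P^r(\ol k)$. In the total space of a direct sum of copies of $\mathcal O_Y(2d)$, let $X'$ be the reduced subscheme defined by
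\begin{equation}\label{eq-cover}
y_{il}^2=H_l^4+f_i^4\qquad(1\le i\le s,\ 0\le l\le r).
\end{equation}
The projection $p:X'\to Y$ is finite. Over $Z'$ it has the section $\sigma_0$ given by $y_{il}=H_l^2$. Moreover, $p$ is \'etale above every point of $Z'$ at which no $H_l$ vanishes.

\begin{lemma}\label{lem-cover}
Let $k'/k$ be an extension and let $\varphi:\P^1_{k'}\to X'_{k'}$ be a morphism. Then $p\circ\varphi$ is constant or factors through $Z'_{k'}$. Consequently, if two points of $Z'(k')$ have $R$-equivalent images under $\sigma_0$, they are $R$-equivalent in $Z'_{k'}$.
\end{lemma}

\begin{proof}
Suppose that some $f_i$ does not vanish identically on $p\circ\varphi$. For each $l$, the functions $H_l/f_i$ and $y_{il}/f_i^2$ define a rational map from $\P^1$ to the genus one curve $y^2=x^4+1$. This map is constant. So the composition of $p\circ\varphi$ with the finite morphism $(H_0:\dots:H_r):\P^r\to\P^r$ is constant, and $p\circ\varphi$ is constant as well. The last assertion follows by projecting a chain of rational curves.
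\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA} (1)]
Take $Y$, $Z'$, $j$ and $z_n$ as in Section \ref{sec3}, and form the cover \eqref{eq-cover} with $H_l=\xi_l^d$. Let $\widetilde X\to X'$ be a resolution and put $\sigma:=\sigma_0\circ j$. By Corollary \ref{cor-model} (1), the map $\sigma$ sends the $\sim$-class of each $z_n$ into the smooth locus of $X'$.

In particular, $\sigma$ induces a rational map $E_h\dashrightarrow\widetilde X$, which extends to a morphism $\iota_0$. Let $X$ be the component of $\widetilde X$ containing its image. It is a smooth connected projective threefold with a $k$-point, so it is geometrically integral. Put $\iota:=\iota_0\circ[2^\nu]$, so that $\iota(3^nP)=\sigma(z_n)$.

If $m\approx n$, then $z_m\sim z_n$, and $\sigma(z_m)$ and $\sigma(z_n)$ are $R$-equivalent in $X$ by Lemma \ref{lem-lift}. Conversely, if these two points are $R$-equivalent in $X$, then they are so in $X'$. By Lemma \ref{lem-cover}, $j(z_m)$ and $j(z_n)$ are then $R$-equivalent in $Z'$. Hence $m\approx n$ by Corollary \ref{cor-model} (2).
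\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA} (2)]
Let $Z\subset\P^N$ be the realization of the graph of Proposition \ref{pro-group}. We form the cover \eqref{eq-cover} with $Y=\P^N$, $Z'=Z$, an even degree $d$, and
$$H_l=(\xi_l^2+\xi_0^2+\dots+\xi_N^2)^{d/2}\qquad(0\le l\le N).$$
These forms have no common complex zero, and none of them has a rational zero. So $\sigma_0$ sends $Z(\Q)$ into the smooth locus of $X'$.

Since $W$ is irreducible, the points $x_n:=\sigma_0(z_n)$ lie on a single component $X$ of a resolution of $X'$. They form a computable sequence. If $m\approx n$, then $x_m$ and $x_n$ are $R$-equivalent over $\Q$ by Lemma \ref{lem-lift}. If they are $R$-equivalent over some extension of $\Q$, then $m\approx n$ by Lemma \ref{lem-cover}, Lemma \ref{lem-real} and Proposition \ref{pro-group}.
\end{proof}

\section{Proof of Theorem \ref{thmB}}\label{sec5}

\subsection{Reduction of a rational curve}

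We need an explicit form of the specialization of $R$-equivalence (compare \cite{Ko04}), which keeps track of the valuations involved.

Put $\widehat K:=k((t))$, with its $t$-adic valuation $v$, and let $u$ be a coordinate on $\P^1$. For a rational number $\mu=p/q$ in lowest terms, with $q>0$, let $v_\mu$ be the Gauss valuation of $\widehat K(u)$ given by
$$v_\mu\Big(\sum b_iu^i\Big)=\min_i\big(v(b_i)+i\mu\big).$$
Its value group is $\frac1q\Z$. Its residue field is $k(w)$, where $w$ denotes both the unit $u^q/t^p$ and its residue.

Let $\varphi:\P^1_{\widehat K}\to\P^r_{\widehat K}$ be a morphism. We view it as a point of $\P^r(\widehat K(u))$ and reduce it at $v_\mu$. The result is a point of $\P^r(k(w))$, that is, a $k$-morphism $\varphi_\mu:\P^1\to\P^r$.

\begin{lemma}\label{lem-newton}
The reductions of $\varphi(0)$ and $\varphi(\infty)$ in $\P^r(k)$ are equal, or are joined by a finite chain of direct links given by morphisms $\varphi_\mu$.
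\end{lemma}

\begin{proof}
Write $\varphi(u)=\big[\sum_{i=0}^ec_iu^i\big]$ with $c_i\in\widehat K^{r+1}$ and $c_0,c_e\ne0$. Thus $\varphi(0)=[c_0]$ and $\varphi(\infty)=[c_e]$. For $c_i\ne0$, let $v(c_i)$ be the least valuation of its coordinates, and let $\ol c_i\in k^{r+1}\setminus\{0\}$ be the residue of $t^{-v(c_i)}c_i$.

Consider an edge of the lower convex hull of the points $(i,v(c_i))$. Let $i'<i''$ be the abscissae of its ends, and let $-\mu=-p/q$ be its slope. Dividing by $t^{v(c_{i'})}u^{i'}$, we find
$$\varphi_\mu(w)=\Big[\sum\ol c_i\,w^{(i-i')/q}\Big],$$
where the sum runs over the points on the edge. Hence $\varphi_\mu(0)=[\ol c_{i'}]$ and $\varphi_\mu(\infty)=[\ol c_{i''}]$. The successive edges give a chain from $[\ol c_0]$ to $[\ol c_e]$.
\end{proof}

\begin{lemma}\label{lem-norm}
Let $a\in k$ be a non-square, and let $\varepsilon\in\widehat K(u)$ satisfy $v_\mu(\varepsilon)>0$. Then $t(1+\varepsilon)$ is not of the form $y_1^2-ay_2^2$ with $y_1,y_2\in\widehat K(u)$.
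\end{lemma}

\begin{proof}
Choose integers $\alpha,\gamma$ with $\alpha q+\gamma p=1$. Then $\varpi:=t^\alpha u^\gamma$ is a uniformizer for $v_\mu$, and $t=\varpi^qw^{-\gamma}$.

Suppose that $t(1+\varepsilon)=y_1^2-ay_2^2$. Write $(y_1,y_2)=\varpi^e(y_1',y_2')$, where $y_1',y_2'$ are integral and their residues $\ol y_1,\ol y_2$ are not both zero. As $a$ is not a square in $k(w)$, we have $\ol y_1^{\,2}-a\ol y_2^{\,2}\ne0$. Therefore
$$q=2e\qquad\text{and}\qquad w^{-\gamma}=\ol y_1^{\,2}-a\ol y_2^{\,2}\ \text{ in }k(w).$$
The first equality forces $\gamma$ to be odd. But the right-hand side of the second has even order at $w=0$, since $a$ is not a square in $k$. This is a contradiction.
\end{proof}

\subsection{Geometrically rational fourfolds}

We use the notation of Section \ref{sec3}. Let $f_1,\dots,f_s$ be forms of equal degree whose zero set in $\P^r$ is $Z'$. Define forms $\Phi_i$ by
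$$\Phi_1:=f_1,\qquad\Phi_{i+1}:=\Phi_i^2-af_{i+1}^{2^i},$$
and put $\Phi:=\Phi_s$, $d:=\deg\Phi$ and $H:=\xi_0^d$. The form $\Phi$ vanishes on $Z'$. Since $a$ is not a square in $k(w)$, induction on $i$ shows that
\begin{equation}\label{eq-zeros}
\{x\in\P^r(k(w))\mid\Phi(x)=0\}=Z'(k(w)).
\end{equation}

Let $X'\to Y_K$ be the conic bundle defined by
\begin{equation}\label{eq-conic}
y_1^2-ay_2^2=t\,(\Phi^2+tH^2)\,y_0^2
\end{equation}
in the bundle of lines of $\mathcal O\oplus\mathcal O(d)\oplus\mathcal O(d)$. It is flat over $Y_K$, and its generic fibre is a smooth conic which acquires a point once $\sqrt a$ is adjoined. So $X'$ is a geometrically integral projective fourfold, rational over $K(\sqrt a)$. Let $X\to X'$ be a resolution.

\begin{proof}[Proof of Theorem \ref{thmB} (1)]
Over $Z'_K$, the conic bundle has the section
$$\sigma_0:\quad(y_0:y_1:y_2)=(1:tH:0).$$
Put $\sigma:=\sigma_0\circ j$. Let $v\in V(k)$ satisfy $v\sim z_n$ for some $n$. By Corollary \ref{cor-model} (1), $j(v)$ is a smooth point of $Y$ with $H\neq0$, so the conic above it is smooth. Hence $\sigma(v)$ is a smooth point of $X'$.

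As before, $\sigma$ induces a morphism $\iota_0:(E_h)_K\to X$. We put $\iota:=\iota_0\circ[2^\nu]$, so that $x_n=\sigma(z_n)$. If $m\approx n$, then $x_m$ and $x_n$ are $R$-equivalent over $K$ by Lemma \ref{lem-lift}.

For the converse, consider the map
$$\mathrm{sp}:X(\widehat K)\to Y(\widehat K)\to Y(k)$$
given by projection followed by reduction. It sends $x_n$ to $j(z_n)$. Take two distinct directly linked points of $X(\widehat K)$. They are the images of $0$ and $\infty$ under a morphism $\P^1_{\widehat K}\to X_{\widehat K}$. Let $\varphi$ be the projection of this morphism to $Y_{\widehat K}\subset\P^r_{\widehat K}$.

We claim that every $\varphi_\mu$ factors through $Z'$. Choose homogeneous coordinates for $\varphi$ in $\widehat K(u)$ whose least $v_\mu$-value is zero, and evaluate $\Phi$ and $H$ on them. If the claim fails for $\mu$, then $v_\mu(\Phi)=0$ by \eqref{eq-zeros}. The lift of $\varphi$ to $X'$ gives a non-zero solution of \eqref{eq-conic} in $\widehat K(u)$. Here $y_0\ne0$, because $a$ is not a square in this field. Thus
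$$\Big(\frac{y_1}{\Phi y_0}\Big)^2-a\Big(\frac{y_2}{\Phi y_0}\Big)^2=t\Big(1+\frac{tH^2}{\Phi^2}\Big),$$
which contradicts Lemma \ref{lem-norm}. This proves the claim.

By Lemma \ref{lem-newton}, the images under $\mathrm{sp}$ of two directly linked points are therefore equal, or are $R$-equivalent points of $Z'$. So if $x_m$ and $x_n$ are $R$-equivalent over $\widehat K$, then $j(z_m)$ and $j(z_n)$ are $R$-equivalent in $Z'$, and $m\approx n$ by Corollary \ref{cor-model} (2). The statement for intermediate fields follows.

Finally, let $A_0(X)\subset\CH_0(X)$ be the subgroup of classes of degree zero. As $X_{K(\sqrt a)}$ is smooth, projective and rational, $A_0(X_{K(\sqrt a)})=0$. Taking norms gives $2A_0(X)=0$. Let $O$ be the origin of $E$. Since $\nu\ge1$,
$$[x_n]-[\iota_0(O)]=2^\nu3^n\,\iota_{0*}\big([P]-[O]\big)=0\quad\text{in }\CH_0(X)$$
for every $n$.
\end{proof}

\subsection{Quartic hypersurfaces}

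\begin{proof}[Proof of Theorem \ref{thmB} (2)]
Let $Z$ be the realization of the graph of Proposition \ref{pro-group}. After a Veronese embedding of large degree, $Z$ is the zero set of quadrics in some $\P^r_\Q$. Identify $\P^r$ with the linear subspace $\{\xi=\eta\}$ of $\P^{2r+1}$, with coordinates $\xi_0,\dots,\xi_r,\eta_0,\dots,\eta_r$. Then $Z$ is the zero set in $\P^{2r+1}$ of quadratic forms $q_1,\dots,q_s$ over $\Q$. Let $X\subset\P^{2r+1}_{\Q(t)}$ be the quartic
$$\sum_{i=1}^sq_i^2+t\sum_{l=0}^r(\xi_l^4-\eta_l^4)=0.$$
It is the generic member of a pencil whose member at $t=\infty$ is smooth, so it is smooth. It is Fano since $r\ge\dim Z=9$, and it contains $Z_{\Q(t)}$. Put $x_n:=z_n$.

If $m\approx n$, then $x_m$ and $x_n$ are joined by a chain of lines of $Z$. Conversely, let $\varphi:\P^1\to X$ be a morphism over $\R((t))$. Each reduction $\varphi_\mu$ is an $\R(w)$-point of the hypersurface $\sum q_i^2=0$. As $\R(w)$ is formally real, $\varphi_\mu$ factors through $Z_\R$. By Lemma \ref{lem-newton}, if $x_m$ and $x_n$ are $R$-equivalent over $\R((t))$, then $z_m$ and $z_n$ are $R$-equivalent in $Z_\R$. Lemma \ref{lem-real} and Proposition \ref{pro-group} give $m\approx n$.
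\end{proof}

\end{document}
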